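\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\LL{\mathcal L}
\newcommand\RR{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[The obstacle problem for elliptic systems]{Optimal regularity and its failure in the obstacle problem for elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the obstacle problem for one elliptic equation are $C^{1,1}$. We show that this is false for strongly elliptic systems, even with a single linear constraint $e\cdot U\ge0$: if $n\ge4$, then for each $s\in(0,1)$ some Lam\'e system has a minimizing solution that is homogeneous of degree $1+s$. In the opposite direction we prove, in every dimension, that solutions are $C^{1,1}$ if the scalar symbol $e\cdot A(x,\xi)^{-1}e$ is close to the reciprocal of a quadratic form. In that case, at each free boundary point either $U$ has a second order Taylor expansion or the free boundary is locally a $C^{1,\gamma}$ hypersurface. This gives the optimal regularity in the two membranes problem for two different second order operators, provided that they are nearly proportional or that one membrane is much stiffer than the other.
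\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the obstacle problem
\begin{equation}\label{P}
\LL U=f-\mu e,\qquad w:=e\cdot U\ge0,\qquad \mu\ge0,\qquad \mu w=0\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $n\ge2$, $U$ takes values in $\R^N$, $e\in\R^N$ is a unit vector, and $\LL$ is a strongly elliptic system of second order. The unknown function $\mu$ is the reaction of the obstacle.

Such problems describe elastic shells confined to a half-space \cite{Pi}, and pairs of membranes that are pressed against each other. In the second case $\LL$ consists of two scalar operators, which differ if the membranes are made of different anisotropic materials.

For $N=1$ the solutions are $C^{1,1}$ \cite{F1,BK}, and the structure of the free boundary is given by Caffarelli's theory \cite{Ca}. For systems, difference quotients give $U\in W^{2,2}$, see \cite{F2,Pi}. Much more is known when one scalar operator acts on all components \cite{HW,FKS}, and for membranes that obey a common law \cite{Si,SY}. The two membranes problem for different operators was taken up by Caffarelli, De Silva and Savin \cite{CDS}. They proved H\"older continuity in general, and $C^{1,\gamma}$ regularity for operators of different orders. Caffarelli, Duque and Vivas \cite{CDV} obtained $C^{1,1}$ regularity for dual pairs $F(M)$, $-F(-M)$, which in the linear case are equal. For coupled systems, optimal regularity is known in the Signorini problem of isotropic elasticity \cite{An} and, recently, in Bernoulli problems \cite{DHN}. To our knowledge it was not known whether the $C^{1,1}$ theorem extends to \eqref{P}, even for two linear membranes. The first difficulty is that the equation no longer gives a pointwise bound for $\mu$. Moreover, no monotonicity formula is available.

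We have two aims. The first is to show that the $C^{1,1}$ theorem does not extend to all systems. From dimension four on it fails for the Lam\'e system, and there is not even a common H\"older exponent for the gradient.

The second is to prove the theorem, in all dimensions, for an open class of coupled systems. The class is defined by a smallness condition on one scalar symbol. It contains nearly proportional pairs of membranes, and pairs with arbitrary anisotropies if one membrane is stiff enough. We do not settle the two membranes problem for all pairs of operators, nor the case of arbitrary systems in dimensions two and three.

The precise statements and the plan of the paper are in Section \ref{sec:main}.

\section*{Basic Notations}
\begin{tabbing}
$\|g\|_r$, $\|g\|_{2,r}$\hspace{1.2cm}\=$(\fint_{B_r}|g|^p)^{1/p}$ with $p:=2n$, and $(\fint_{B_r}|g|^2)^{1/2}$,\\
$\alpha$, $\gamma$\>the H\"older exponent of the data, $0<\alpha<1$, and $\gamma:=\alpha/2$,\\
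$Z$, $\Gamma$\>the contact set $\{w=0\}$ and the free boundary $\partial\{w>0\}\cap B_1$,\\
$t_+$, $t_-$\>the positive and negative parts of $t$,\\
$|W|$\>the Euclidean norm of a matrix,\\
$c$, $C$\>positive constants, called universal if they depend only on $n,N,\Lambda,\alpha$.
\end{tabbing}

\section{Main Results}\label{sec:main}

\subsection{Setup}
Let $\LL U=A^{il}(x)\partial_{il}U+B^i(x)\partial_iU$, where $A^{il}=A^{li}$ and $B^i$ are $N\times N$ matrices of class $C^\alpha(\overline{B_1})$. Put $A(x,\xi):=A^{il}(x)\xi_i\xi_l$. We assume that
$$|A^{il}|\le\Lambda,\qquad A(x,\xi)a\cdot a\ge\Lambda^{-1}|\xi|^2|a|^2\quad\text{for all }\xi\in\R^n,\ a\in\R^N.$$
A solution is a map $U\in W^{2,2}(B_1)$ that satisfies \eqref{P} almost everywhere, for some $\mu\in L^2$. Constrained minimizers of uniformly convex quadratic energies with $C^{1,\alpha}$ coefficients are locally of this class, by difference quotients. A $C^{2,\alpha}$ obstacle can be absorbed into $f$.

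The response of $w$ to the reaction $\mu$ has the symbol
$$K(x,\xi):=e\cdot A(x,\xi)^{-1}e,$$
which is comparable to $|\xi|^{-2}$. Our hypothesis is that for each $x$ there is a quadratic form $q_x$ such that
\begin{equation}\label{H}
|q_x(\xi)K(x,\xi)-1|\le\eps\qquad\text{for all }\xi\ne0.
\end{equation}

\begin{AAA}
There is a universal $\eps>0$ with the following property. If \eqref{H} holds and $f\in C^\alpha(\overline{B_1})$, then every solution of \eqref{P} is locally $C^{1,1}$, and
$$\|D^2U\|_{L^\infty(B_{1/2})}\le C\big(\|U\|_{W^{1,2}(B_1)}+\|f\|_{C^\alpha(B_1)}\big).$$
The constant $C$ depends on $n,N,\Lambda,\alpha$ and on the $C^\alpha$ norms of the coefficients.
\end{AAA}

\begin{BBB}
Let $U$ be as in Theorem A and let $x_0\in\Gamma$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $U$ has a second order Taylor expansion at $x_0$;
\item[(ii)] there are a quadratic polynomial $Q$ with values in $e^\perp$, a unit vector $\nu$ and $b>0$ such that
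$$U(x)=Q(x)+\tfrac b2\big((x-x_0)\cdot\nu\big)_+^2\,A(x_0,\nu)^{-1}e+o(|x-x_0|^2).$$
\end{itemize}
In case \textup{(ii)}, $\Gamma$ is a $C^{1,\gamma}$ hypersurface near $x_0$.
\end{BBB}

For two membranes these theorems take the following form. Let $L_j=a_j^{il}\partial_{il}+b_j^i\partial_i$, $j=1,2$, be scalar operators with $C^\alpha$ coefficients and $\Lambda^{-1}I\le a_j\le\Lambda I$. Let $\tau_1,\tau_2>0$ be the tensions, normalized by $\tau_1+\tau_2=1$.

\begin{corollary}\label{cor:two}
There is $\eps_0=\eps_0(n,\Lambda,\alpha)>0$ such that the following holds whenever
$$\tau_1\tau_2\,\|a_1-a_2\|_{L^\infty}^2\le\eps_0 .$$
If $f_1,f_2\in C^\alpha$ and $u_1,u_2\in W^{2,2}$ satisfy
$$\tau_1L_1u_1=f_1-\mu,\quad \tau_2L_2u_2=f_2+\mu,\quad u_1\ge u_2,\quad\mu\ge0,\quad \mu(u_1-u_2)=0,$$
then $u_1,u_2\in C^{1,1}_{loc}$, and the alternative of Theorem B holds.
\end{corollary}

\begin{proof}
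Take $U=(\sqrt{\tau_1}u_1,\sqrt{\tau_2}u_2)$, $\LL=\operatorname{diag}(L_1,L_2)$ and $e=(\sqrt{\tau_2},-\sqrt{\tau_1})$. With $q_j=a_j\xi\cdot\xi$ we have $K=\tau_2/q_1+\tau_1/q_2$, and
$$(\tau_2q_1+\tau_1q_2)K-1=\tau_1\tau_2\frac{(q_1-q_2)^2}{q_1q_2}.\qedhere$$
\end{proof}

Hypothesis \eqref{H} cannot be dropped. For $N=n$ and $\kappa>0$ consider the Lam\'e operator and its energy,
$$\LL_\kappa U=\Delta U-\frac{\kappa}{1+\kappa}\nabla\dv U,\qquad J_\kappa(U)=\int_{B_1}|DU|^2+\frac\kappa2|DU-DU^T|^2 .$$

\begin{CCC}
Let $n\ge4$ and $s\in(0,1)$. There are $\kappa>0$ and a solution $U$ of \eqref{P}, with $\LL=\LL_\kappa$ and $f=0$, such that $U$ is homogeneous of degree $1+s$ and $w\not\equiv0$. It is the unique minimizer of $J_\kappa$ with its boundary values under the constraint $e\cdot U\ge0$. In particular, $w\notin C^{1,\beta}(B_{1/2})$ for $\beta>s$.
\end{CCC}

The integrand of $J_\kappa$ is uniformly convex, but the corresponding Lam\'e constants are outside the range of ordinary materials. Theorem A applies to the same family when $\kappa$ is small.

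\subsection{Strategy of the proofs}
After freezing the coefficients, $w$ solves $\Delta w=F\chi_{\{w>0\}}$, where $F$ contains a small singular integral of $\mu$. This gives $W^{2,s}$ estimates for large finite $s$. It still allows $F$ to grow by a factor close to one at every dyadic scale, so the errors have to be summed.

We show that, once $F$ dominates the errors due to the data, every scale is either thin or close to a flat scale. At a thin scale $\mu$ is small compared with $F$. There the norm of the averaged Hessian of $w$ decreases by a fixed multiple of the rescaled mass of $\mu$, so these masses are summable. At a flat scale $U$ is near a half-space solution, and an improvement of flatness controls all smaller scales.

An alternative between flatness and control of the growth is used in place of a monotonicity formula by Dipierro and Karakhanyan \cite{DK} and by De Silva and Savin \cite{DS}, for two-phase Bernoulli problems. Following the quadratic part of a solution through dyadic scales is a technique of Andersson, Lindgren and Shahgholian \cite{ALS}. Pointwise $L^p$ moduli for the force are used by Monneau \cite{Mo}.

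For Theorem C, axial symmetry in $\R^4$ reduces the problem to a half-plane. There we match a classical clamped biharmonic function in a wedge \cite{Wi} with an explicit reaction outside the wedge.

\subsection{Structure of the paper}
Section \ref{sec:tec} contains the preliminary estimates, and Section \ref{sec:flat} the improvement of flatness. Theorems A and B are proved in Sections \ref{sec:A} and \ref{sec:B}. Section \ref{sec:C} proves Theorem C and is independent of the others.

\section{Technicalities}\label{sec:tec}

\subsection{Singular integrals}
Let $T$ be a Fourier multiplier whose symbol is smooth, even and homogeneous of degree zero. Let $[T]$ be the $C^d(\mathbb S^{n-1})$ norm of the symbol, with $d=d(n)$ large. Then $T$ has norm at most $C_s[T]$ on $L^s$ for $1<s<\infty$. Away from the origin it has an even kernel $G$ with $|G|+|x||\nabla G|\le C[T]|x|^{-n}$, see \cite{St}. For $g\in L^p(\R^n)$ supported in $B_1$ put
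$$T_rg:=\int_{|x|>r}Gg,\qquad M_r(g):=\sup_{R\ge1}R^{-\gamma}\|g\|_{Rr}.$$

\begin{lemma}\label{lem:CZ}
\textup{(a)} For $r>0$ and $R\ge1$ we have $\|Tg-T_rg\|_{Rr}\le C[T]R^\gamma M_r(g)$.

\textup{(b)} Suppose that $|g_0|\le1$ and $\|g-g_0\|_r\le r^\gamma$ for all $r>0$. Then there is a constant $g_1$ with $|g_1|\le C[T]$ and $\|Tg-g_1\|_r\le C[T]r^\gamma$ for all $r>0$.
\end{lemma}

\begin{proof}
Let $[T]=1$ and $\rho=2Rr$. The $L^p$ bound gives $\|T(g\chi_{B_\rho})\|_{Rr}\le C\|g\|_\rho$. The kernel bounds give
$$\sup_{B_{Rr}}|T(g\chi_{\R^n\setminus B_\rho})-T_\rho g|\le C\sum_{j\ge1}2^{-j}\|g\|_{2^j\rho},\qquad |T_\rho g-T_rg|\le C\sum_{1\le 2^j\le4R}\|g\|_{2^jr}.$$
Since $0<\gamma<1$, (a) follows.

For (b), take $\zeta\in C_c^\infty(B_1)$ with $\zeta(0)=1$, and put $h=g-g_0\zeta$. Then $M_r(h)\le Cr^\gamma$, so $T_rh$ converges as $r\to0$, with error at most $Cr^\gamma$. Apply (a) to $h$, and note that $T\zeta$ is bounded and Lipschitz.
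\end{proof}

Suppose now that $\LL$ has constant coefficients and no first order term. For compactly supported $V\in W^{2,2}$ we have $D^2V=\RR\LL V$, where $\RR$ has the symbol $\xi_i\xi_lA(\xi)^{-1}$. Let $S$ be the multiplier with symbol $qK-1$. This symbol is at most $\eps$ in size, and its derivatives on the sphere have universal bounds. By interpolation,
\begin{equation}\label{S}
[S]\le C\delta,\qquad \delta:=\sqrt\eps .
\end{equation}

\subsection{Higher integrability}

\begin{lemma}\label{lem:W2s}
Assume \eqref{H} with a small universal $\eps$. If $2\le s\le 2n/\alpha$ and $\rho<1$, then every solution satisfies
$$\|U\|_{W^{2,s}(B_\rho)}\le C\big(\|U\|_{W^{1,2}(B_1)}+\|f\|_{L^s(B_1)}\big).$$
Here $C$ also depends on $\rho$ and on the $C^\alpha$ norms of the coefficients.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff function in a small ball $B$ centered at $x_0$. Put $V=\zeta U$ and $\tilde\mu=\zeta\mu$. Then
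$$A^{il}(x_0)\partial_{il}V=g-\tilde\mu e,\qquad g=g_0+\chi_B\big(A^{il}(x_0)-A^{il}\big)\partial_{il}V,$$
where $|g_0|\le C\chi_B(|f|+|U|+|DU|)$. Let $\RR$ and $S$ be the multipliers associated with $x_0$. Then
$$q_{x_0}(\partial)(\zeta w)=\RR'g-\tilde\mu-S\tilde\mu,$$
where $\RR'$ is a combination of entries of $\RR$. The left side vanishes almost everywhere on $Z$, and $\tilde\mu=0$ outside $Z$. Hence $(I+\chi_ZS)\tilde\mu=\chi_Z\RR'g$.

By \eqref{S}, a Neumann series inverts $I+\chi_ZS$ on every $L^s$ with $2\le s\le2n/\alpha$. Thus $D^2V=\mathcal Mg$ for a linear operator $\mathcal M$ with universal bounds on these spaces. If $B$ is small, a second Neumann series gives $\|D^2V\|_{L^s}\le C\|g_0\|_{L^s}$. The lemma follows after finitely many applications of the Sobolev inequality.
\end{proof}

From now until the end of Section \ref{sec:B}, \eqref{H} holds with $\eps$ at least this small.

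\subsection{Freezing the coefficients}
Let $U$ be as in Theorem A, with $\|U\|_{W^{1,2}}+\|f\|_{C^\alpha}\le1$. Let $x_0\in Z\cap B_{3/4}$. Then $U$ solves \eqref{P} for the operator $A^{il}(x_0)\partial_{il}$ and the force
$$\tilde f=f-B^i\partial_iU+\big(A^{il}(x_0)-A^{il}\big)\partial_{il}U.$$
Put $f_0=(f-B^i\partial_iU)(x_0)$. Lemma \ref{lem:W2s} with $s=2n/\alpha$ gives $DU\in C^\gamma$ and
\begin{equation}\label{frozen}
\|\tilde f(x_0+\cdot)-f_0\|_r\le Cr^\gamma\qquad\text{for }r\le1/8.
\end{equation}
We move $x_0$ to the origin and change variables linearly so that $q_{x_0}(\xi)=|\xi|^2$. This changes $\Lambda$ by a universal factor. Finally we multiply $U$ by a nonnegative cutoff function, equal to one near the origin, and by a small constant. The result is a solution of the following kind.

\begin{defn}
A solution in $\R^n$ is normalized if $\LL$ has constant coefficients and no first order term, \eqref{H} holds with $q=|\xi|^2$, the functions $U\in W^{2,p}$ and $f,\mu\in L^p$ are supported in $B_1$, and
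$$w(0)=0,\qquad|f_0|\le1,\qquad\|f-f_0\|_r\le r^\gamma\quad\text{for all }r>0.$$
\end{defn}

\subsection{Global solutions of the scalar problem}
We use the following part of Caffarelli's theory, see \cite{Ca,PSU}.

\begin{theorem}\label{th:Caff}
Let $v\ge0$ solve $\Delta v=\chi_{\{v>0\}}$ in $\R^n$, with $v(0)=0$ and $v\le C(1+|x|^2)$. Then $v$ is convex. If $\{v=0\}$ has positive measure, then $v(\rho x)/\rho^2$ converges locally uniformly as $\rho\to0$, either to $0$ or to $\frac12(x\cdot\nu)_+^2$ with $|\nu|=1$.
\end{theorem}

\section{Improvement of flatness}\label{sec:flat}

In this section $\LL$ has constant coefficients and no first order term. A \emph{model} for the constant force $f_0$ is a map
$$P=Q+\tfrac b2(x\cdot\nu-t)_+^2A(\nu)^{-1}e,\qquad b>0,\quad|\nu|=1,\quad t\in\R,$$
where $Q$ is a quadratic polynomial with $e\cdot Q=0$ and $\LL Q=f_0-be$. A model solves \eqref{P} with force $f_0$ and with
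$$w_P=\tfrac b2K(\nu)(x\cdot\nu-t)_+^2,\qquad \mu_P=b\chi_{\{x\cdot\nu<t\}}.$$
By ellipticity, $(a,\beta)\mapsto A(\nu)a+\beta e$ is an isomorphism from $e^\perp\times\R$ to $\R^N$, with universal bounds. So an error in the equation $\LL Q=f_0-be$ can be removed by changes of comparable size in $D^2Q$ and $b$. We call this \emph{correcting} the model.

\begin{lemma}\label{lem:decay}
There are universal $\lambda,\theta_0\in(0,1/10)$ and $C$ with the following property. Let $U$ be a solution in $B_1$ with $w(0)=0$, and let $P$ be a model for $f_0$. Suppose that
$$\|U-P\|_{2,1}\le E,\qquad\|f-f_0\|_1\le\theta_0E,\qquad 0<E\le\theta_0b .$$
Then there is a model $P'$ for $f_0$ such that $\|U-P'\|_{2,\lambda}\le\lambda^{2+\gamma}E$ and
$$\sup_{B_1}|Q'-Q|+|b'-b|+b|\nu'-\nu|+b|t'-t|\le CE.$$
\end{lemma}

\begin{proof}
We may take $b=1$ and $\nu=e_n$. The constants $\lambda$ and $C$ are fixed in Steps 2 and 3. Suppose that the claim fails for a sequence $\LL_j,U_j,P_j,E_j$ with $\theta_0=1/j$. After passing to a subsequence, $\LL_j\to\LL$.

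\emph{Step 1: compactness.} Put $V_j=(U_j-P_j)/E_j$, and test the difference of the two equations with $\zeta^2V_j$, where $\zeta$ is a cutoff function. We have
$$(\mu_j-\mu_{P_j})(w_j-w_{P_j})=-\mu_jw_{P_j}-\mu_{P_j}w_j .$$
Therefore G\aa rding's inequality gives
\begin{equation}\label{cacc}
\int_{B_{3/4}}|DV_j|^2+E_j^{-2}\int_{B_{3/4}}\big(\mu_jw_{P_j}+\mu_{P_j}w_j\big)\le C.
\end{equation}
Along a subsequence, $V_j\to V$ weakly in $W^{1,2}(B_{3/4})$ and strongly in $L^2(B_{3/4})$.

The map $U_j-Q_j$ is a solution with force $f_j-f_{0,j}+e$. By Lemma \ref{lem:W2s}, the Lipschitz constant of $w_j-w_{P_j}$ in $B_{1/2}$ is at most $C(1+(t_j)_-^2)$. This function tends to zero in $L^2$, and $w_j(0)=0$. Hence $(t_j)_-^2=o(1)(1+(t_j)_-^2)$. So we may assume that $t_j\to t\in[0,\infty]$.

\emph{Step 2: the linear problem.} By \eqref{cacc}, $e\cdot V=0$ in $\{x_n<t\}$, and $\mu_j/E_j\to0$ in $L^1_{loc}(\{x_n>t\}\cap B_{3/4})$. Thus $\LL V=0$ in $\{x_n>t\}$. Also, the projection of $\LL V$ on $e^\perp$ vanishes in all of $B_{3/4}$. It follows that
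$$\int A^{il}\partial_lV\cdot\partial_i\varphi=0\qquad\text{for all }\varphi\in W_0^{1,2}(B_{3/4})\text{ with }e\cdot\varphi=0\text{ in }\{x_n<t\}.$$
The constraint on $V$ and $\varphi$ is preserved by tangential translations and by cutoff functions. Hence difference quotients bound all tangential derivatives of $V$ in $W^{1,2}_{loc}$. On each side of $\{x_n=t\}$ the equations can be solved for $\partial_{nn}V$, since $A(e_n)$ and its compression to $e^\perp$ are invertible. So $V$ has universal $C^3$ bounds on each side, within $B_{1/2}$. On the interface, $A(e_n)$ applied to the jump of $\partial_nV$ is parallel to $e$.

If $t\ge2\lambda$, let $\Pi=Y$ be the second order Taylor polynomial of $V$ at the origin. If $t<2\lambda$, let $Y$ and $Y^+$ be the Taylor polynomials at $te_n$ from below and from above. In this case let $\Pi$ equal $Y$ below the interface and $Y^+$ above it. In both cases $|V-\Pi|\le C\lambda^3\le\frac12\lambda^{2+\gamma}$ in $B_\lambda$, if $\lambda$ is small. Moreover $e\cdot Y=0$ and $\LL Y=-\dot be$ for some number $\dot b$.

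\emph{Step 3: the new model.} Suppose that $t<2\lambda$. By continuity of $V$ and the jump condition,
\begin{equation}\label{tangent}
Y^+=Y+(x_n-t)(\dot\nu\cdot x-\dot t)A(e_n)^{-1}e+\tfrac12(x_n-t)^2a
\end{equation}
for some $\dot\nu\perp e_n$, $\dot t\in\R$ and $a\in\R^N$. The equation $\LL Y^+=0$ determines $a$ from $Y,\dot\nu,\dot t$. If $t\ge2\lambda$, put $\dot\nu=0$ and $\dot t=0$. In both cases $Y,\dot b,\dot\nu,\dot t$ have universal bounds.

Let $P_j'$ have the parameters
$$Q_j+E_jY,\qquad1+E_j\dot b,\qquad\frac{e_n+E_j\dot\nu}{|e_n+E_j\dot\nu|},\qquad t_j+E_j\dot t,$$
corrected by $o(E_j)$ so that it is a model for $\LL_j$ and $f_{0,j}$. We claim that $(P_j'-P_j)/E_j\to\Pi$ uniformly in $B_\lambda$. This is clear if $t\ge2\lambda$. Otherwise we use that a model depends in a $C^1$ way on its parameters. The limit is $Y$ below the interface. Above it, the limit has the form \eqref{tangent} and is annihilated by $\LL$, so it equals $Y^+$.

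Thus $P_j'$ has the required properties for large $j$, which is a contradiction.
\end{proof}

\begin{defn}
A solution with $w(0)=0$ is $\theta$-flat at scale $r$ if, for some model $P$ for $f_0$,
$$\|U-P\|_{2,r}\le\theta br^2\qquad\text{and}\qquad\|f-f_0\|_\rho\le\theta^2b(\rho/r)^\gamma\quad\text{for all }\rho\le r.$$
\end{defn}

\begin{corollary}\label{cor:flat}
There is a universal $\theta>0$ such that, if $U$ is $\theta$-flat at scale $r$, then some model $P_\infty$ with $b/2\le b_\infty\le2b$ and $t_\infty\ge0$ satisfies
$$\|U-P_\infty\|_{2,\rho}\le Cb(\rho/r)^\gamma\rho^2\qquad\text{for all }\rho\le r.$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:decay} at the scales $\rho_k=\lambda^kr$, with $E_k=\theta b\lambda^{k\gamma}$. For small $\theta$ the total change in $b$ is at most $b/2$, so the iteration never stops. We obtain models $P_k$ with $\|U-P_k\|_{2,\rho_k}\le E_k\rho_k^2$. Summing the increments, degree by degree for $Q_k$, we see that the parameters converge and that
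$$\rho_k^{-2}\sup_{B_{\rho_k}}|Q_k-Q_\infty|+|b_k-b_\infty|+b|\nu_k-\nu_\infty|+b\rho_k^{-1}|t_k-t_\infty|\le CE_k .$$
Since $w(0)=0$, we have $t_\infty\ge0$. Therefore $|P_k-P_\infty|\le CE_k\rho_k^2$ in $B_{\rho_k}$, and the claim follows.
\end{proof}

\section{Thinness vs flatness: Proof of Theorem A}\label{sec:A}

\subsection{The effective force}
Let $U$ be normalized, so that $D^2U=\RR f-\RR(\mu e)$. Let $H_0$ be the constant that Lemma \ref{lem:CZ}(b) associates with $\RR f$. Define
$$H(r):=H_0-\RR_r(\mu e),\qquad W(r):=e\cdot H(r),\qquad m(r):=\tr W(r),\qquad M(r):=M_r(\mu).$$
Here $W(r)$ is a symmetric $n\times n$ matrix. By Lemma \ref{lem:CZ}, for $R\ge1$,
\begin{equation}\label{osc}
\|D^2U-H(r)\|_{Rr}\le CR^\gamma\big(M(r)+r^\gamma\big),\qquad |H(r)|\le C+C\int_{|x|>r}\frac{\mu}{|x|^n}.
\end{equation}
Put $F:=\tr(e\cdot\RR f)-S\mu$. Then $\Delta w+\mu=F$. Since $\Delta w=0$ almost everywhere on $Z$,
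\begin{equation}\label{F}
\Delta w=F\chi_{\{w>0\}},\qquad\mu=F\chi_Z .
\end{equation}
The kernel of the identity vanishes away from the origin, so $m(r)=\tr(e\cdot H_0)-S_r\mu$. By Lemma \ref{lem:CZ} and \eqref{S},
$$\|F-m(r)\|_{Rr}\le CR^\gamma\big(\delta M(r)+r^\gamma\big).$$
As $\mu\le|F|$, this gives $M(r)\le|m(r)|+C\delta M(r)+Cr^\gamma$. For small $\delta$ we conclude that
\begin{equation}\label{M}
M(r)\le2|m(r)|+Cr^\gamma,\qquad\|F-m(r)\|_{Rr}\le CR^\gamma\big(\delta|m(r)|+r^\gamma\big).
\end{equation}

\begin{defn}
A scale $r\le1$ is active if $r^\gamma\le\delta|m(r)|$. An active scale is $\eta$-thin if $m(r)>0$ and $M(r)\le\eta\,m(r)$.
\end{defn}

If $r$ is active, then $|m(r/2)-m(r)|\le C\delta M(r)\le C\delta|m(r)|$. So $|m(r/2)|\ge2^{-\gamma}|m(r)|$ when $\delta$ is small. In other words,
\begin{equation}\label{persist}
\text{if $r$ is active, then $r/2$ is active.}
\end{equation}

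\subsection{Thin scales}
Put $I(r):=\int_{B_r\setminus B_{r/2}}\mu|x|^{-n}$, and note that $I(r)\le CM(r)$.

\begin{lemma}\label{lem:thin}
There are universal $\eta,c>0$ such that, if $\delta\le\eta$ and $r$ is $\eta$-thin, then
$$|W(r/2)|\le|W(r)|-c\,I(r).$$
\end{lemma}

\begin{proof}
Write $W,m,I$ for the values at $r$. By \eqref{osc}, $\|D^2w-W\|_r\le C\eta m$. Since $w$ and $\nabla w$ vanish at the origin, Morrey's inequality gives
$$|w(x)-\tfrac12Wx\cdot x|\le C\eta mr^2\qquad\text{in }B_r.$$
From $w\ge0$ we see that all eigenvalues of $W$ are at least $-C\eta m$. Their sum is $m$, so $|W|\le2m$. With $\hat x=x/|x|$ we also get $|W\hat x\cdot\hat x|\le C\eta m$ on $Z\cap(B_r\setminus B_{r/2})$.

Now $W(r/2)=W-\int_{B_r\setminus B_{r/2}}G\mu$, where $G$ is the kernel of the multiplier $K(\xi)\,\xi\otimes\xi$. We compare it with the Hessian of the Newtonian kernel. By \eqref{S},
$$G(x)=\frac{\mathrm{Id}-n\,\hat x\otimes\hat x+O(\delta)}{\sigma_n|x|^n},\qquad\sigma_n:=|\mathbb S^{n-1}|.$$
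Hence $\tr(WG)\ge m/(2\sigma_n|x|^n)$ on $Z\cap(B_r\setminus B_{r/2})$, if $\eta$ is small. Recall that $\mu\ge0$, that $\mu$ vanishes outside $Z$, and that $I\le C\eta m$. We obtain
$$|W(r/2)|^2\le|W|^2-\frac{mI}{\sigma_n}+CI^2\le|W|^2-\frac{|W|I}{4\sigma_n}.$$
Taking square roots proves the lemma.
\end{proof}

\subsection{The alternative}
Fix $\theta$ as in Corollary \ref{cor:flat} and $\eta$ as in Lemma \ref{lem:thin}.

\begin{prop}\label{prop:alt}
There are universal $\eps_1,\rho_0>0$ with the following property. If $\eps\le\eps_1$ and $r$ is active, then $m(r)>0$. Moreover, either $r$ is $\eta$-thin, or $U$ is $\theta$-flat at some scale in $[\rho_0r,r]$, with $b\le2m(r)$.
\end{prop}

\begin{proof}
Suppose that the claim fails for normalized solutions $U_j$ and active scales $r_j$, with $\eps_j\to0$ and $\rho_0=1/j$. We may assume that $\LL_j\to\LL$. The limit operator has $K(\xi)=|\xi|^{-2}$.

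Replace $U_j$ by $U_j(r_jx)/(|m(r_j)|r_j^2)$, and rescale the other functions accordingly. By \eqref{M}, along a subsequence,
\begin{equation}\label{Fj}
\|F_j-\sigma\|_R\le C\delta_jR^\gamma\qquad\text{for }R\ge1,
\end{equation}
where $\sigma=\pm1$ is the sign of $m(r_j)$. Since $w_j\ge0$ and $w_j(0)=0$, \eqref{F} and Harnack's inequality give $\sup_{B_R}w_j\le CR^2\|F_j\|_{2R}$. So a subsequence of $w_j$ converges weakly in $W^{2,p}_{loc}$ to some $v\ge0$ of at most quadratic growth, with $v(0)=0$. The limit satisfies
$$\Delta v=\sigma-\mu_\infty,\qquad\mu_\infty\ge0,\qquad\mu_\infty v=0.$$
The minimum principle excludes $\sigma=-1$. Hence $m(r_j)>0$ and $\Delta v=\chi_{\{v>0\}}$.

\emph{Case 1: $\{v=0\}$ has measure zero.} Then $|Z_j\cap B_R|\to0$ for each $R$. By \eqref{F} and \eqref{Fj},
$$\sup_{R\ge1}R^{-\gamma}\|\mu_j\|_R\le\sup_{R\ge1}R^{-\gamma}\|\chi_{Z_j}\|_R+C\delta_j\to0 .$$
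So $r_j$ is $\eta$-thin for large $j$, a contradiction.

\emph{Case 2: $\{v=0\}$ has positive measure.} Let $v_0$ be the limit given by Theorem \ref{th:Caff}. If $v_0=0$, let $\nu$ be any unit vector. Choose $\rho_j\to0$ so slowly that $\rho_j\ge1/j$, $\delta_j\rho_j^{-n/p}\to0$, and $w_j(\rho_jx)/\rho_j^2\to v_0$ locally uniformly. Replace $U_j$ by $U_j(\rho_jx)/\rho_j^2$. Then \eqref{Fj} gives $\|F_j-1\|_R\le o(1)R^\gamma$ for $R\ge1$. Consequently
$$\mu_j\rightharpoonup1-\Delta v_0,\qquad\sup_{R\ge1}R^{-\gamma}\|\mu_j\|_R\le2.$$
By \eqref{osc} there are quadratic polynomials $Q_j$ with values in $e^\perp$ such that, along a subsequence, $U_j-Q_j\rightharpoonup V$ in $W^{2,p}_{loc}$. The limit satisfies $e\cdot V=v_0$ and $\|D^2V\|_R\le CR^\gamma$ for $R\ge1$. By the equation, the constants $f_{0,j}-\LL_jQ_j$ converge to some $f_*$, and
$$\LL V=f_*-e+(\Delta v_0)e.$$
Thus $Q:=V-v_0A(\nu)^{-1}e$ solves $\LL Q=f_*-e$ in $\R^n$. By Liouville's theorem it is a quadratic polynomial. Also $e\cdot Q=0$, because $K(\nu)=1$.

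Now $\LL_j(Q_j+Q)=f_{0,j}-e+o(1)$. Correcting this error, we obtain models $P_j$ with $b_j\to1$ and $\|U_j-P_j\|_{2,1}\to0$. Here we take $t=1$ if $v_0=0$, and $t=0$ otherwise. The condition on the force holds for large $j$ because $r_j$ is active and $\delta_j\to0$. So the original solution is $\theta$-flat at scale $\rho_jr_j$, with $b\le2m(r_j)$. This is again a contradiction.
\end{proof}

\subsection{Quadratic growth}
We now fix a universal $\eps>0$ for which all the preceding statements hold.

\begin{prop}\label{prop:growth}
Every normalized solution satisfies
$$\inf_{\ell\ \mathrm{affine}}\|U-\ell\|_{2,r}\le Cr^2\qquad\text{for all }r\le1.$$
Moreover, either $\int\mu|x|^{-n}<\infty$, or $U$ is $\theta$-flat at some scale.
\end{prop}

\begin{proof}
Let $r_k=2^{-k}$, $k\ge0$. Let $k_0$ be the first index for which $r_k$ is active. Let $k_1\ge k_0$ be the first index for which $r_k$ is active and not $\eta$-thin. Either may be infinite.

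For $k<k_0$, \eqref{M} gives $I(r_k)\le Cr_k^\gamma$. These terms have a bounded sum, so $|W(r_{k_0})|\le C$ by \eqref{osc}, if $k_0<\infty$. By \eqref{persist}, the scales $r_k$ with $k_0\le k<k_1$ are thin. Lemma \ref{lem:thin} then gives
$$\sum_{k<k_1}I(r_k)\le C.$$
Hence, for $r_{k_1}\le r\le1$, we obtain in turn $|H(r)|\le C$, $M(r)\le C$ and $\|D^2U\|_r\le C$ from \eqref{osc} and \eqref{M}. If $k_1=\infty$, both claims follow.

If $k_1<\infty$, then $U$ is $\theta$-flat at a scale $r_*\in[\rho_0r_{k_1},r_{k_1}]$, with $b\le C$. The bound $\|D^2U\|_r\le C$ extends to $r\ge r_*$ by inclusion. Let $P_\infty$ be given by Corollary \ref{cor:flat}. Its estimate at $\rho=r_*$ shows that $\inf_\ell\|Q_\infty-\ell\|_{2,r_*}\le Cr_*^2$. So $|D^2P_\infty|\le C$, and the same estimate gives the claim for $r\le r_*$.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $\|U\|_{W^{1,2}}+\|f\|_{C^\alpha}\le1$. By Proposition \ref{prop:growth} and the reduction to normalized solutions,
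\begin{equation}\label{growth}
\inf_{\ell\ \mathrm{affine}}\|U(x_0+\cdot)-\ell\|_{2,r}\le Cr^2\qquad\text{for }x_0\in\Gamma\cap B_{3/4},\ r\le1/4 .
\end{equation}
This bounds $D^2U$ at its Lebesgue points in $\Gamma\cap B_{1/2}$.

Let $x\in B_{1/2}\setminus\Gamma$ and $d=\min\{\dist(x,\Gamma),1/8\}$. There is an affine $\ell$ with $\|U(x+\cdot)-\ell\|_{2,d}\le Cd^2$. This is trivial if $d=1/8$. Otherwise it follows from \eqref{growth} at a nearest point of $\Gamma$.

In $B_d(x)$, either $w>0$ or $w\equiv0$. In the first case $A^{il}\partial_{il}U=f-B^i\partial_iU$ there. In the second case $U$ takes values in $e^\perp$ and solves the projection of this system on $e^\perp$, which is again strongly elliptic. The right side is bounded in $C^\gamma$ by Lemma \ref{lem:W2s}. So the interior Schauder estimates \cite{ADN} give $|D^2U(x)|\le C$.
\end{proof}

\section{Stratification: Proof of Theorem B}\label{sec:B}

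By rescaling we may assume that $x_0\in B_{1/4}$. Normalize $U$ at $x_0$.

Suppose that $\int\mu|x|^{-n}<\infty$. Then $H(r)$ converges as $r\to0$. Since $\mu$ is bounded near the origin by Theorem A, also $M(r)\to0$. Now (i) follows from \eqref{osc} and Morrey's inequality.

Otherwise Corollary \ref{cor:flat} applies, by Proposition \ref{prop:growth}. Since $U\in C^{1,1}$, its estimate implies $U-P_\infty=o(|x|^2)$. This gives (i) if $t_\infty>0$, and (ii) if $t_\infty=0$. The two cases exclude each other.

It remains to describe $\Gamma$ near a point $x_0$ of type (ii). We return to the original coordinates. By \eqref{frozen}, for a small fixed $r$ the frozen problem at $x_0$ is $\theta/2$-flat at scale $r$. The frozen coefficients and $f_0$ depend continuously on the point, and \eqref{frozen} is uniform. So, after correcting the model, the frozen problem is $\theta$-flat at scale $r$ at every $x_1\in\Gamma$ close to $x_0$. Corollary \ref{cor:flat} gives models $P_{x_1}$, with $b_{x_1}$ comparable to $b$ and $t_{x_1}\ge0$, such that
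\begin{equation}\label{unif}
\|U(x_1+\cdot)-P_{x_1}\|_{2,\rho}\le C\rho^{2+\gamma}\qquad\text{for }\rho\le r.
\end{equation}

We claim that $t_{x_1}=0$. If not, then $\|w(x_1+\cdot)\|_{2,\rho}\le C\rho^{2+\gamma}$ for small $\rho$. Take $y\to x_1$ with $w(y)>0$. Let $x_2\in\Gamma$ be nearest to $y$, and put $d=|y-x_2|$. Suppose that $t_{x_2}\ge2d$. Then in $B_d(y)$ the reaction of $U$ is zero, while that of the model is $b_{x_2}$. Test the difference of the two equations with a bump function in $B_d(y)$. By \eqref{frozen} and \eqref{unif} we get $b_{x_2}\le Cd^\gamma$, which is false for small $d$. Hence $t_{x_2}\to0$ as $y\to x_1$. Passing to the limit in \eqref{unif} at $x_2$, we find
$$\|w(x_1+\cdot)\|_{2,\rho}\ge c\rho^2-C\rho^{2+\gamma}.$$
This is a contradiction for small $\rho$, and the claim is proved.

Now compare \eqref{unif} at two points $x_1,x_2\in\Gamma$, on a scale $\rho$ comparable to $|x_1-x_2|$. The two profiles $w_P$ differ by at most $C\rho^{2+\gamma}$ in mean. For small $\rho$ they are therefore both positive on a ball of radius $c\rho$. There they are polynomials, and comparing coefficients gives
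$$|\nu_{x_1}-\nu_{x_2}|\le C|x_1-x_2|^\gamma,\qquad|(x_1-x_2)\cdot\nu_{x_1}|\le C|x_1-x_2|^{1+\gamma}.$$
By Whitney's extension theorem, $\Gamma$ is contained in a $C^{1,\gamma}$ graph within a small cylinder around $x_0$. If $\Gamma$ omitted a point of the graph, its complement in the cylinder would be connected. Then $w>0$ and $\mu=0$ almost everywhere in the cylinder. This would give $U\in C^2$, contrary to (ii). So $\Gamma$ is the whole graph. \qed

\section{Singular minimizers: Proof of Theorem C}\label{sec:C}

It is enough to treat $n=4$, since one can add dummy variables and zero components. Write $x=(x',z)\in\R^3\times\R$ and take $e=e_4$. Put $\rho=|x'|=r\cos\phi$ and $z=r\sin\phi$, with $|\phi|\le\pi/2$. For $\LL_\kappa$ we have $K(\xi)=(|\xi|^2+\kappa\xi_4^2)/|\xi|^4$. We therefore look for $w,\mu\ge0$ with $\mu w=0$ and
\begin{equation}\label{scalar}
\Delta^2w+(\Delta+\kappa\partial_z^2)\mu=0\qquad\text{in }\mathcal D'(\R^4\setminus\{0\}).
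\end{equation}
For $h=h(\rho,z)$ we have $\Delta(h/\rho)=(h_{\rho\rho}+h_{zz})/\rho$. So, away from the axis, \eqref{scalar} is the same equation for $\tilde w=\rho w$ and $\tilde\mu=\rho\mu$ in the half-plane $\{\rho>0\}$, with the planar Laplacian.

\subsection{The function $w$}
On $[0,\pi/2]$ consider
$$\Theta(\phi):=-\frac{\cos((2+s)\phi)}{\cos s\phi}=-\cos2\phi+\sin2\phi\,\tan s\phi .$$
We have $\Theta(0)=-1$, $\Theta(\pi/2)=1$ and $\Theta'(\pi/2)=-2\tan(s\pi/2)<0$. So the maximum of $\Theta$ exceeds $1$ and is attained only in the interior. Let $\omega\in(0,\pi/2)$ be the smallest maximum point. Define
$$\tilde w:=r^{2+s}\big(\Theta(\omega)\cos s\phi+\cos((2+s)\phi)\big)\chi_{\{|\phi|<\omega\}} .$$
The bracket equals $(\Theta(\omega)-\Theta(\phi))\cos s\phi$. Hence $\tilde w$ is positive for $|\phi|<\omega$, and it vanishes with its gradient on $|\phi|=\omega$. Its planar Laplacian is
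$$g\,\chi_{\{|\phi|<\omega\}},\qquad g:=4(1+s)\Theta(\omega)\,r^s\cos s\phi .$$
The function $g$ is harmonic and positive.

\subsection{The reaction}
Let $\beta=\sqrt{1+\kappa}$. For a constant $C_0>0$ put
$$\tilde\mu:=C_0\operatorname{Im}\big[(|z|+i\beta\rho)^s\big]\chi_{\{|\phi|>\omega\}}.$$
In $\{|\phi|>\omega\}$ this function is annihilated by $\partial_\rho^2+(1+\kappa)\partial_z^2$. It is analytic and odd in $\rho$ near the axis. So $\mu=\tilde\mu/\rho$ is positive and smooth in $\{|\phi|>\omega\}$, including the axis. Thus \eqref{scalar} holds away from $|\phi|=\omega$. By symmetry it remains to check the ray $\phi=\omega$.

Let $\mathbf t=(\cos\omega,\sin\omega)$ and $\mathbf n=(-\sin\omega,\cos\omega)$ be the tangent and the normal to this ray. Then
$$\partial_\rho^2+(1+\kappa)\partial_z^2=a_1\partial_{\mathbf n}^2+2a_2\partial_{\mathbf n}\partial_{\mathbf t}+a_3\partial_{\mathbf t}^2,\qquad a_1=1+\kappa\cos^2\omega,\quad a_2=\kappa\sin\omega\cos\omega .$$
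The double and single layers on the ray cancel if and only if
\begin{equation}\label{match}
a_1\tilde\mu=g,\qquad a_1\partial_{\mathbf n}\tilde\mu+2a_2\partial_{\mathbf t}\tilde\mu=\partial_{\mathbf n}g .
\end{equation}
The first equation determines $C_0>0$.

For the second, put $\zeta(\phi)=\sin\phi+i\beta\cos\phi$ and $\psi=\arg\zeta(\omega)=\arctan(\beta\cot\omega)$. At $\phi=\omega$ we have $|\zeta|^2=a_1$ and $\zeta'/\zeta=-(a_2+i\beta)/a_1$. Hence, at $r=1$,
$$\frac{\partial_{\mathbf n}\tilde\mu}{\tilde\mu}=-s\,\frac{a_2+\beta\cot s\psi}{a_1},\qquad\frac{\partial_{\mathbf t}\tilde\mu}{\tilde\mu}=s,\qquad\frac{\partial_{\mathbf n}g}{g}=-s\tan s\omega .$$
So the second equation in \eqref{match} reads
\begin{equation}\label{root}
\beta\cot s\psi=\kappa\sin\omega\cos\omega+(1+\kappa\cos^2\omega)\tan s\omega .
\end{equation}
For $\kappa=0$ the left side is $\cot(s\pi/2-s\omega)$. This exceeds $\tan s\omega$, because $s<1$. As $\kappa\to\infty$ the left side is $O(\sqrt\kappa)$, while the right side grows linearly. Hence \eqref{root} has a root $\kappa>0$. For this $\kappa$, \eqref{scalar} holds.

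\subsection{The vector field}
For $\lambda\notin\mathbb Z$ the operator $\Delta_{\mathbb S^3}+\lambda(\lambda+2)$ is invertible. So $\Delta$ maps the homogeneous distributions of degree $\lambda$ on $\R^4\setminus\{0\}$ bijectively onto those of degree $\lambda-2$. The function $\mu$ has degree $s-1$ and is bounded on $\mathbb S^3$. Therefore there is $\Phi\in W^{4,2}_{loc}(\R^4\setminus\{0\})$, homogeneous of degree $3+s$, with $\Delta^2\Phi=-\mu$. Put
$$U:=(\Delta\Phi)\,e+\kappa\nabla\partial_z\Phi .$$
Then $U$ is homogeneous of degree $1+s$, and so $U\in W^{2,2}(B_1)$. Since $\dv U=(1+\kappa)\partial_z\Delta\Phi$, we have $\LL_\kappa U=-\mu e$. By \eqref{scalar},
$$\Delta^2(e\cdot U)=-(\Delta+\kappa\partial_z^2)\mu=\Delta^2w .$$
Both $e\cdot U$ and $w$ have degree $1+s$, so they are equal. Thus $U$ solves \eqref{P}.

Finally, let $\varphi\in W_0^{1,2}(B_1)$ satisfy $e\cdot(U+\varphi)\ge0$. Then $e\cdot\varphi\ge0$ on $Z$, and
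$$J_\kappa(U+\varphi)-J_\kappa(U)=J_\kappa(\varphi)+2(1+\kappa)\int_{B_1}\mu\,e\cdot\varphi\ge J_\kappa(\varphi).$$
So $U$ is the unique minimizer. \qed

\begin{thebibliography}{99}

\bibitem{ADN} {\sc S. Agmon, A. Douglis, L. Nirenberg}: Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. {\it Comm. Pure Appl. Math.} {\bf 17} (1964), 35--92.

\bibitem{An} {\sc J. Andersson}: Optimal regularity for the Signorini problem and its free boundary. {\it Invent. Math.} {\bf 204} (2016), 1--82.

\bibitem{ALS} {\sc J. Andersson, E. Lindgren, H. Shahgholian}: Optimal regularity for the no-sign obstacle problem. {\it Comm. Pure Appl. Math.} {\bf 66} (2013), 245--262.

\bibitem{BK} {\sc H. Brezis, D. Kinderlehrer}: The smoothness of solutions to nonlinear variational inequalities. {\it Indiana Univ. Math. J.} {\bf 23} (1974), 831--844.

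\bibitem{Ca} {\sc L.A. Caffarelli}: The obstacle problem revisited. {\it J. Fourier Anal. Appl.} {\bf 4} (1998), 383--402.

\bibitem{CDS} {\sc L.A. Caffarelli, D. De Silva, O. Savin}: The two membranes problem for different operators. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 34} (2017), 899--932.

\bibitem{CDV} {\sc L.A. Caffarelli, L. Duque, H. Vivas}: The two membranes problem for fully nonlinear operators. {\it Discrete Contin. Dyn. Syst.} {\bf 38} (2018), 6015--6027.

\bibitem{DHN} {\sc G. De Philippis, J. Hirsch, M. Nahon}: Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems. {\it Preprint}, arXiv:2609.12180.

\bibitem{DS} {\sc D. De Silva, O. Savin}: Lipschitz regularity of solutions to two-phase free boundary problems. {\it Int. Math. Res. Not.} (2019), 2204--2222.

\bibitem{DK} {\sc S. Dipierro, A.L. Karakhanyan}: Stratification of free boundary points for a two-phase variational problem. {\it Adv. Math.} {\bf 328} (2018), 40--81.

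\bibitem{FKS} {\sc A. Figalli, S. Kim, H. Shahgholian}: Constraint maps with free boundaries: the obstacle case. {\it Arch. Ration. Mech. Anal.} {\bf 248} (2024).

\bibitem{F1} {\sc J. Frehse}: On the regularity of the solution of a second order variational inequality. {\it Boll. Un. Mat. Ital. (4)} {\bf 6} (1972), 312--315.

\bibitem{F2} {\sc J. Frehse}: On systems of second-order variational inequalities. {\it Israel J. Math.} {\bf 15} (1973), 421--429.

\bibitem{HW} {\sc S. Hildebrandt, K.-O. Widman}: Variational inequalities for vector-valued functions. {\it J. Reine Angew. Math.} {\bf 309} (1979), 191--220.

\bibitem{Mo} {\sc R. Monneau}: Pointwise estimates for Laplace equation. Applications to the free boundary of the obstacle problem with Dini coefficients. {\it J. Fourier Anal. Appl.} {\bf 15} (2009), 279--335.

\bibitem{PSU} {\sc A. Petrosyan, H. Shahgholian, N. Uraltseva}: {\it Regularity of free boundaries in obstacle-type problems}. Graduate Studies in Mathematics, 136. American Mathematical Society, 2012.

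\bibitem{Pi} {\sc P. Piersanti}: On the improved interior regularity of the solution of a second order elliptic boundary value problem modelling the displacement of a linearly elastic elliptic membrane shell subject to an obstacle. {\it Discrete Contin. Dyn. Syst.} {\bf 42} (2022), 1011--1037.

\bibitem{SY} {\sc O. Savin, H. Yu}: On the multiple membranes problem. {\it J. Funct. Anal.} {\bf 277} (2019), 1581--1602.

\bibitem{Si} {\sc L. Silvestre}: The two membranes problem. {\it Comm. Partial Differential Equations} {\bf 30} (2005), 245--257.

\bibitem{St} {\sc E.M. Stein}: {\it Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\bibitem{Wi} {\sc M.L. Williams}: Stress singularities resulting from various boundary conditions in angular corners of plates in extension. {\it J. Appl. Mech.} {\bf 19} (1952), 526--528.

\end{thebibliography}
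\end{document}
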